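\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}\def\HH{\mathbb{H}}
\def\cF{\mathcal{F}}\def\cW{\mathcal{W}}\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}\def\cQ{\mathcal{Q}}\def\tM{\widetilde M}

\title[Dehn twists and dynamical coherence]{Dehn twists, growth of periods and dynamical coherence on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonatti and Zhang obtained robustly dynamically coherent partially hyperbolic diffeomorphisms by composing a non-transitive Anosov flow with Dehn twists along transverse tori to which the flow never returns. We show that, after a time change, their conclusions hold for every Anosov flow on an oriented closed $3$-manifold and every family of disjoint transverse tori.

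This follows from a necessary and sufficient condition for coherence, which applies whenever a large time of an Anosov flow is composed with a diffeomorphism preserving the transversality of its bundles. Either the composition makes the lengths of closed center curves grow at most linearly, and it is robustly dynamically coherent and plaque expansive, or one of these lengths grows exponentially, and it is robustly incoherent. In particular, the unit tangent bundle of a closed hyperbolic surface carries stably ergodic, dynamically coherent diffeomorphisms of infinite order in the mapping class group.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The papers \cite{BPP,BZ,BGP,BGHP} build partially hyperbolic diffeomorphisms from large times of Anosov flows. Our goal is to decide when this construction gives dynamically coherent diffeomorphisms, and in particular to remove the no-return hypothesis from the theorem of Bonatti and Zhang \cite{BZ}. The answer rests on a topological result about the symmetries of an Anosov flow, which we state first.

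\subsection{Growth of periods under a self orbit equivalence}

Let $X$ be a smooth Anosov vector field on a closed connected $3$-manifold $M$, with flow $X_t$ and splitting $E^s\oplus\RR X\oplus E^u$. Its weak bundles $E^{cs}$, $E^{cu}$ are tangent to $C^1$ foliations $\cF^{cs}$, $\cF^{cu}$ \cite{HP}. We do not assume that $X$ is transitive. The period of a closed orbit $\gamma$ is denoted by $\ell(\gamma)$. We call $\gamma$ \emph{reversible} if a positive multiple of $\gamma$ is freely homotopic to a negative multiple of a closed orbit.

A \emph{self orbit equivalence} is a homeomorphism $\beta$ of $M$ which sends oriented orbits to oriented orbits.

\begin{definition}
We say that $\beta$ has \emph{linear growth} if there is $C$ such that $\ell(\beta^n\gamma)\le Cn\,\ell(\gamma)$ for all closed orbits $\gamma$ and all $n\ge1$. It has \emph{exponential growth} if $\liminf_{n\to+\infty}\frac1n\log\ell(\beta^n\gamma)>0$ for some closed orbit $\gamma$.
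\end{definition}

\begin{mainthm}\label{t.growth}
Every self orbit equivalence has either linear or exponential growth. In the second case, the orbit $\gamma$ can be chosen reversible.
\end{mainthm}

The closest earlier results are the estimates of Barthelm\'e and Fenley \cite{BF} for the periods inside a free homotopy class, and the study in \cite{EMP} of self orbit equivalences under which every closed orbit is periodic.

\subsection{A criterion for dynamical coherence}

A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are an invariant splitting $E^s_f\oplus E^c_f\oplus E^u_f$ into lines and $n\geq1$ such that
$$\|Df^n|_{E^s_f(x)}\|<\min\{1,\|Df^n|_{E^c_f(y)}\|\}\le\max\{1,\|Df^n|_{E^c_f(y)}\|\}<\|Df^n|_{E^u_f(z)}\|$$
whenever $x=y=z$. It is \emph{absolutely} partially hyperbolic if this holds for all $x,y,z$. We write $\cW^s$, $\cW^u$ for its strong foliations. It is \emph{dynamically coherent} if $E^{cs}_f$ and $E^{cu}_f$ are tangent to invariant foliations $\cW^{cs}$ and $\cW^{cu}$. These intersect along a center foliation $\cW^c$.

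An invariant foliation $\cW$ is \emph{plaque expansive} if the following holds for some $\varepsilon>0$. If two bi-infinite sequences satisfy $x_{m+1}\in\cW_\varepsilon(f(x_m))$, $y_{m+1}\in\cW_\varepsilon(f(y_m))$ and $d(x_m,y_m)<\varepsilon$, then $x_0$ and $y_0$ are in the same local leaf.

\begin{definition}
We call $f$ \emph{stably coherent} if every diffeomorphism $C^1$-close to $f$ is dynamically coherent, has a uniquely integrable center bundle, and has plaque expansive foliations $\cW^{cs}$, $\cW^{cu}$ and $\cW^c$.

We say that $f$ is \emph{leaf conjugate to $\beta$} if a homeomorphism $h$ sends an invariant center foliation of $f$ to the orbit foliation of $X$, and $hfh^{-1}$ permutes the orbits as $\beta$ does.
\end{definition}

Following \cite{BGHP}, given a smooth diffeomorphism $\varphi$, one says that $X$ is \emph{$\varphi$-transverse to itself} if
$$D\varphi(E^u)\pitchfork E^{cs}\quad\text{and}\quad D\varphi^{-1}(E^s)\pitchfork E^{cu}.$$
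Then $\varphi\circ X_t$ is absolutely partially hyperbolic for large $t$ \cite[Proposition 2.4]{BGHP}. Barthelm\'e, Fenley and Potrie \cite{BFP} proved that it is a \emph{collapsed Anosov flow}: it is a factor of a self orbit equivalence, by a map which sends orbits to center curves but may merge them. Section~\ref{ss.beta} gives a direct construction of the self orbit equivalence $\beta_\varphi$ associated to $\varphi$. It is homotopic to $\varphi$ and does not depend on $t$.

It is asked in \cite[Section 1.4]{BGHP} which of these examples are dynamically coherent, and whether the coherent ones are plaque expansive. The next theorem answers both questions for large $t$.

\begin{mainthm}\label{t.criterion}
Assume that $X$ is $\varphi$-transverse to itself. Then there is $t_0$ such that exactly one of the following holds.
\begin{enumerate}
\item The map $\beta_\varphi$ has linear growth. For every $t\ge t_0$, the diffeomorphism $\varphi\circ X_t$ is stably coherent, and every diffeomorphism $C^1$-close to it is leaf conjugate to $\beta_\varphi$.
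\item The map $\beta_\varphi$ has exponential growth. For every $t\ge t_0$, no diffeomorphism $C^1$-close to $\varphi\circ X_t$ has a foliation tangent to its center bundle.
\end{enumerate}
\end{mainthm}

The obstruction in the second case is not special to this construction.

\begin{theorem}\label{t.obstruction}
If some partially hyperbolic diffeomorphism is leaf conjugate to a self orbit equivalence $\beta$, then $\beta$ has linear growth.
\end{theorem}

\subsection{Dehn twists along transverse tori}

Let $T$ be an embedded torus transverse to $X$. The weak foliations induce transverse foliations $\cF^s_T$, $\cF^u_T$ on $T$. If these have compact leaves in a common homotopy class $\alpha$, put $G_T=\ZZ\alpha$. Otherwise put $G_T=\pi_1(T)$. By \cite[Theorems 1.2 and 1.3]{BZ}, a class $u$ belongs to $G_T$ exactly when there is a smooth loop $(\psi_s)$ of diffeomorphisms of $T$, based at the identity, whose orbits represent $u$ and for which $\psi_s(\cF^u_T)\pitchfork\cF^s_T$ for all $s$.

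A \emph{Dehn twist along $T$ directed by $u$} is a diffeomorphism supported in a collar of $T$, where it reads $(x,s)\mapsto(\psi_s(x),s)$ for some loop whose orbits represent $u$. A \emph{time change} of $X$ is its product by a smooth positive function.

\begin{mainthm}\label{t.twists}
Let $X$ be a smooth Anosov vector field on an oriented closed $3$-manifold, let $T_1,\dots,T_k$ be transverse tori, and let $u_i\in G_{T_i}$.
\begin{enumerate}
\item If the tori are pairwise disjoint, there are a time change $Y$ of $X$ and Dehn twists $\Psi_i$ along $T_i$ directed by $u_i$, with disjoint supports, such that
$$\Psi_1\circ\cdots\circ\Psi_k\circ Y_t$$
is absolutely partially hyperbolic and stably coherent for all large $t$.
\item Even if the tori intersect, the isotopy class of the product of these Dehn twists contains an absolutely partially hyperbolic, stably coherent diffeomorphism.
\end{enumerate}
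\end{mainthm}

Bonatti and Zhang \cite{BZ}, extending an example of \cite{BPP}, obtained partial hyperbolicity, robust coherence and plaque expansivity, with $Y=X$, when every orbit meets $\bigcup T_i$ at most once. This hypothesis forces $X$ to be non-transitive. It also bounds the center derivatives of all iterates, and their proof of coherence uses this bound. Partial hyperbolicity without the hypothesis is due to \cite{BGP,BGHP}. The new conclusion in Theorem~\ref{t.twists} is stable coherence.

\subsection{Further consequences}

Diffeomorphisms which move points along the orbits of an Anosov flow are dynamically coherent, see \cite{Ma}. As noted in \cite[Section 2]{BFP}, all the collapsed Anosov flows over a transitive flow that were known to be coherent have an iterate fixing every center leaf. On unit tangent bundles, a pseudo-Anosov component prevents coherence \cite{BGHP,BFFP}, and the case of Dehn twists is left open in \cite{BFFP}.

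\begin{corollary}\label{c.surface}
Let $\tau$ be a mapping class of a closed oriented hyperbolic surface $S$. The induced mapping class of $T^1S$ contains a dynamically coherent partially hyperbolic diffeomorphism if and only if $\tau$ has no pseudo-Anosov component. In that case it contains one which is stably coherent, volume preserving and stably ergodic.
\end{corollary}

The last two corollaries, and nothing else in the paper, use a smoothing theorem from the preprint of Bowden and Massoni \cite{BM}.

\begin{corollary}\label{c.realize}
Assume that $M$ and the weak bundles are orientable. A self orbit equivalence is leaf conjugate to a partially hyperbolic diffeomorphism if and only if it has linear growth. The diffeomorphism can then be chosen stably coherent and homotopic to it.
\end{corollary}

\begin{corollary}\label{c.graph}
Let $M$ be an oriented graph manifold, not Seifert fibered, carrying a skew $\RR$-covered Anosov flow with orientable weak bundles. Then $M$ has a stably coherent partially hyperbolic diffeomorphism homotopic to the identity, no iterate of which fixes every center leaf.
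\end{corollary}

Examples of such flows are built in \cite[Section 3]{BF}.

\begin{Remark}
Our proof of coherence needs $t$ to be large. We do not decide whether \emph{every} collapsed Anosov flow whose self orbit equivalence has linear growth is dynamically coherent.
\end{Remark}

\section{Preliminaries: Anosov flows in the universal cover}

We use the same notation for objects on $M$ and for their lifts to the universal cover $\tM$, and we put $\Gamma=\pi_1(M)$. The metric is adapted: $\|DX_t|_{E^s}\|$ and $\|DX_{-t}|_{E^u}\|$ are at most $e^{-\lambda t}$ for $t\ge0$, with $\lambda>0$. The length $|I|$ of an orbit segment is measured in time, and $V_r(A)$ is the closed $r$-neighborhood of $A$.

\subsection{The orbit space}

We recall some facts from \cite{Ba1,Fe1}. The space $\cO$ of orbits in $\tM\simeq\RR^3$ is a plane with two transverse foliations. Weak leaves in $\tM$ are properly embedded planes, and a transversal to a weak foliation meets each leaf at most once. A weak stable and a weak unstable leaf share at most one orbit. The stabilizer of a weak leaf is trivial or infinite cyclic, and in the second case the leaf contains exactly one lift of a closed orbit.

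In particular an orbit of $\tM$ crosses a small flow box at most once. The local theory of hyperbolic flows \cite{FH} therefore gives $\varepsilon_0>0$ and $K\geq1$, with $K\varepsilon_0<1$, such that the following hold in $\tM$ for $\varepsilon\le\varepsilon_0$.
\begin{itemize}
\item[(H1)] If $d(x,y)\le\varepsilon$, the strong unstable leaf of $x$ meets $\cF^{cs}(y)$ within length $K\varepsilon$ from $x$. If moreover $y=X_s(x)$, then $|s|\le K\varepsilon$.
\item[(H2)] If $X_{[0,r]}(x)\subset V_\varepsilon(o)$ for an orbit $o$, there is $y\in o$ such that $d(X_sx,X_sy)\le K\varepsilon e^{-\lambda\min\{s,r-s\}}$ for $s\in[0,r]$.
\item[(H3)] If $d(X_rx,gx)\le\varepsilon$ with $r\ge1$ and $g\in\Gamma$, there are $y$ and $r'$ such that $X_{r'}y=gy$, $|r-r'|\le K\varepsilon$ and $d(X_sx,X_sy)\le K\varepsilon$ for $s\in[0,r]$.
\end{itemize}
By (H2), distinct orbits are at Hausdorff distance more than $\varepsilon_0$.

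\subsection{Lozenges and strings}

Assume here that $M$, $E^s$ and $E^u$ are oriented. A self orbit equivalence is then called \emph{oriented} if it preserves the transverse orientations of both weak foliations. We picture the unstable leaves of $\cO$ as horizontal and oriented to the right.

A \emph{lozenge} is the interior of a properly embedded, trivially foliated square of $\cO$ with two opposite vertices removed. The two other vertices are its \emph{corners}. Each quadrant at a point contains at most one lozenge with that corner. We need three known results.
\begin{itemize}
\item[(L1)] If $g\in\Gamma\setminus\{1\}$ has fixed points in $\cO$, they are the vertices of a tree whose edges are the lozenges with a corner fixed by $g$. These lozenges are pairwise disjoint and $g$-invariant, all the vertices have the same stabilizer, and $g$ translates adjacent vertices in opposite flow directions \cite{Fe2,BaF}.
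\item[(L2)] Call a vertex a \emph{pivot} if it is a corner of lozenges in two adjacent quadrants. Pivots project to finitely many closed orbits. Indeed, the other corners of these two lozenges lie on branching leaves, of which there are finitely many in $M$ \cite[Theorem F]{Fe3}.
\item[(L3)] If $\Gamma$ is not virtually solvable, every subgroup isomorphic to $\ZZ^2$ contains a non-trivial element with a fixed point in $\cO$ \cite{Ba2,BaF}.
\end{itemize}

\begin{Remark}\label{r.tree}
Suppose that an oriented self orbit equivalence fixes the closed orbit under a vertex of such a tree. Then one of its lifts fixes that vertex and its four quadrants, and hence every vertex and every lozenge of the tree.
\end{Remark}

A tree without pivots is called a \emph{string}. Its vertices $o_i$ are indexed by an interval of $\ZZ$, with $o_{i+1}$ adjacent to $o_i$ and on its right. If a deck transformation, or a lift of an oriented self orbit equivalence, preserves the string, then it shifts the index by a constant. The following estimate appears in \cite{BF}.

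\begin{lemma}\label{l.string}
In a string, $d(\cF^{cs}(o_i),\cF^{cs}(o_j))\ge\varepsilon_0\lfloor|i-j|/2\rfloor$. A deck transformation which shifts a string non-trivially has no fixed point in $\cO$.
\end{lemma}

\begin{proof}
Put $F_i=\cF^{cs}(o_i)$. Weak leaves of distinct vertices are disjoint, because a leaf contains at most one lift of a closed orbit. As $o_{i-1}$ and $o_{i+1}$ lie in opposite quadrants of $o_i$, both $F_i$ and $\cF^{cu}(o_i)$ separate $F_{i-1}$ from $F_{i+1}$. So no weak unstable leaf meets both $F_{i-1}$ and $F_{i+1}$, and (H1) gives the inequality.

If the shift is not zero, the string is bi-infinite. By the inequality, the leaves $F_i$ cut all of $\tM$ into slabs indexed by $\ZZ$, and these slabs are shifted.
\end{proof}

\section{Twist-like self orbit equivalences}\label{s.twistlike}

Let $\cT$ be a finite, possibly empty, family of disjoint embedded incompressible tori. We always take $\cT=\emptyset$ if $\Gamma$ is virtually solvable. A \emph{wall} is a lift to $\tM$ of one of these tori. A \emph{piece} is the closure of a component of the complement of the walls. The stabilizer of a piece acts cocompactly on it.

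\begin{definition}
An oriented self orbit equivalence is \emph{twist-like} if, for some $\cT$, it fixes every closed orbit having a lift invariant under a non-trivial element of the stabilizer of a piece. A self orbit equivalence is \emph{virtually twist-like} if a positive power lifts to a twist-like one on a finite cover.
\end{definition}

This property is unchanged if $(X,\beta)$ is replaced by $(-X,\beta^{-1})$. This section proves the following proposition, whose second item is the source of coherence.

\begin{proposition}\label{p.fast}
Let $\beta$ be virtually twist-like.
\begin{enumerate}
\item The map $\beta$ has linear growth.
\item There is $N>0$ with the following property. Let $(x_m)_{m\ge0}$ be points of $\tM$ with $x_{m+1}=X_{t_m}\beta(x_m)$ and $t_m\ge N$. If an orbit $o'$ satisfies $d(x_m,\beta^mo')\le\varepsilon_0$ for all $m\geq 0$, then $o'\subset\cF^{cs}(x_0)$.
\end{enumerate}
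\end{proposition}

We will cut the orbits, in an invariant way, into segments whose lengths change by a bounded amount at each iteration. A point which advances faster than this bound leaves each segment after finitely many steps. It therefore reaches the place where two given orbits separate.

\subsection{Surfaces adapted to the flow}

Assume that $M$, $E^s$, $E^u$ are oriented, and fix $\cT$. Let $o,o'$ be orbits in the same weak unstable leaf, with $o'$ on the right of $o$. As $x$ runs along $o$, the strong unstable segment from $x$ to $o'$ has length increasing from $0$ to $\infty$. Let $\mu(o,o')\in o$ be the point where this length is $1$. The map $\mu$ is a $\Gamma$-equivariant homeomorphism from the space of such pairs onto $\tM$. The point $\mu(o,o')$ moves forward when $o'$ approaches $o$.

Let $Q$ be a lozenge invariant under $g\ne1$. We identify its closure with $[-\infty,\infty]^2$ minus two vertices, so that its corners are $a=(-\infty,-\infty)$ and $b=(\infty,\infty)$, the first coordinate increases to the right along unstable leaves, and $g$ or $g^{-1}$ acts by $(u,v)\mapsto(u+1,v-1)$. Put
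$$Q'=\RR^2\cup(\{-\infty\}\times\RR)\cup(\RR\times\{\infty\}),\qquad \sigma_Q(u,v)=\mu\big((u,v),(\infty,v)\big).$$
Then $\sigma_Q\colon Q'\to\tM$ is a continuous $g$-equivariant section of $\tM\to\cO$, and $Q'/\langle g\rangle$ is a compact annulus. The two boundary lines of $Q'$ are sent into $\cF^{cs}(a)$ and $\cF^{cu}(b)$.

The surfaces in the next proof are a variant of the Birkhoff tori of \cite{Ba2,BaF}.

\begin{lemma}\label{l.walls}
There are $R>0$ and a $\Gamma$-invariant family $\cQ$ of lozenges, each invariant under a non-trivial element stabilizing a wall, such that $\Sigma=\bigcup_{Q\in\cQ}\sigma_Q(Q')$ has the following properties.
\begin{enumerate}
\item The set $\Sigma$ is closed, and it meets orbit segments of length $1$ in a bounded number of points.
\item A compact orbit segment whose interior misses $\Sigma$ lies in $V_R(P)$ for some piece $P$.
\item If $g\neq1$ stabilizes a piece $P$ and no non-trivial power of $g$ stabilizes a wall of $P$, then every $g$-invariant orbit lies in $V_R(P)$.
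\end{enumerate}
\end{lemma}

\begin{proof}
Take a wall $T$. By (L3), its stabilizer contains an element $g_1\ne1$ fixing an orbit $o_1$. Choose $g_2$ in the same stabilizer, independent of $g_1$. In the tree of $g_1$, a finite chain of lozenges joins $o_1$ to $g_2o_1$.

Let $Q$ be a lozenge of this chain, with corners $a,b$ as above. The boundary lines of $\sigma_Q(Q')$ are $g_1$-equivariantly homotopic to $a$ and $b$ inside the planes $\cF^{cs}(a)$ and $\cF^{cu}(b)$. This gives an equivariant strip from $a$ to $b$. Concatenating these strips and their translates by $\langle g_2\rangle$, we get a $\langle g_1,g_2\rangle$-equivariant map $\RR^2\to\tM$. Its image $D_T$ lies in the union of the sets $\sigma_Q(Q)$, for the lozenges used, and of the weak leaves of their corners.

Since $\tM$ is contractible, this map is equivariantly homotopic to a parametrization of $T$. The homotopy is proper and stays in some $V_R(T)$. Counting intersections modulo $2$, we obtain:
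\begin{itemize}
\item[$(*)$] a path meets $D_T$ if its ends lie outside $V_R(T)$, on opposite sides of $T$.
\end{itemize}
We do this for one wall over each torus, with a common $R$, and we use translates for the other walls. Let $\cQ$ consist of all $\Gamma$-translates of the lozenges used. Then $\Sigma$ is the union of the $\Gamma$-translates of finitely many compact sets, each meeting every orbit at most once. This proves (1).

For (2), let $I$ first be disjoint from $\Sigma$ and from the countably many weak leaves with non-trivial stabilizer. Then $I$ misses every $D_T$. Start from any piece $P$. If some point of $I$ is outside $V_R(P)$, cross the wall of $P$ which separates $P$ from that point, and repeat with the new piece. By $(*)$ we never cross back. As $I$ meets finitely many pieces, the process stops at a piece with $I\subset V_R(P)$. The general case follows by taking limits, since $\Sigma$ is closed and the closed sets $V_R(P)$ form a locally finite family.

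For (3), let $o$ be $g$-invariant. Suppose that $x\in o$ lies outside $V_R(P)$, beyond a wall $T$ of $P$. The points $g^{\pm1}x$ also lie outside $V_R(P)$, beyond the walls $g^{\pm1}T\neq T$. By $(*)$, the orbit $o$ meets $D_T$ both before and after $x$. It does not lie in a weak leaf of a corner used for $D_T$: otherwise it would be that corner, and a power of $g$ would stabilize $T$. So $o$ belongs to two different lozenges of one tree, contradicting (L1).
\end{proof}

\subsection{Bounded change of length near a piece}

\begin{lemma}\label{l.distortion}
Let $B$ be twist-like for $\cT$. There is $C$ such that $|B(I)|\le|I|+C$ for every piece $P$ and every compact orbit segment $I\subset V_R(P)$.
\end{lemma}

\begin{proof}
The function $\Delta(I)=|B(I)|-|I|$ is $\Gamma$-invariant, additive under concatenation, and bounded on segments of length at most $1$. There are finitely many pieces modulo $\Gamma$, so we fix $P$, with stabilizer $H$. Let $\varepsilon>0$ be small.

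Consider a segment $J=X_{[0,r]}(x)$ with $r\ge1$ and $d(X_rx,gx)\le\varepsilon$ for some $g\in H$. By (H3), it is close to a segment $J'$ going from a point $y$ to $gy$. This segment covers a closed orbit an integer number of times, and $B$ fixes that orbit, so $\Delta(J')=0$. By uniform continuity, $B(J)$ stays close to $B(J')$, and their corresponding ends are close. By (H1) and (H2) their lengths are close. Thus $|\Delta(J)|\le1$ if $\varepsilon$ is small enough.

Cover $V_R(P)$ by the $H$-translates of compact sets $U_1,\dots,U_q$ of diameter at most $\varepsilon$. The initial point of $I$ lies in some $HU_i$. Cut $I$ at its last point in $HU_i$. On the first part, $\Delta$ is bounded by the above. Remove this part and then a further segment of length at most $1$, so that the remainder misses $HU_i$. After at most $q$ such steps nothing remains.
\end{proof}

\subsection{Proof of Proposition~\ref{p.fast}}

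Lifting to a finite cover, or applying $\beta^{\pm1}$, multiplies periods by bounded factors. Item (2) does not depend on the lift of $\beta$. Moreover, if $(x_m)$ is as in (2) for $\beta$, then $(x_{jm})$ is as in (2) for $\beta^j$. We may therefore assume that $\beta$ is twist-like.

Define $B$ by
$$B(\mu(o,o'))=\mu(\beta o,\beta o').$$
It descends to a self orbit equivalence which acts on $\cO$ as $\beta$ does. So $B$ is twist-like, and it differs from $\beta$ by a bounded time along the orbits. The corners of the lozenges of $\cQ$ project to closed orbits fixed by $\beta$. Remark~\ref{r.tree} gives $\beta(\cQ)=\cQ$, and therefore
$$B(\Sigma)=\Sigma.$$
By Lemmas~\ref{l.walls} and~\ref{l.distortion},
\begin{equation}\label{e.cell}
|B(I)|\le|I|+C\quad\text{whenever the interior of $I$ misses }\Sigma.
\end{equation}

Let $n(\gamma)$ be the number of points of the projection of $\Sigma$ on a closed orbit $\gamma$. It is invariant under $\beta$, and at most a constant times $\ell(\gamma)$. By \eqref{e.cell}, we have $\ell(\beta^m\gamma)\le\ell(\gamma)+Cm\max\{1,n(\gamma)\}$. This proves (1).

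For (2), choose $N$ so large that $x_{m+1}$ comes after $B(x_m)$ by a time at least $C+1$. We require this for both orientations of $E^u$. Let $o$ be the orbit of $x_0$ and let $o''=\cF^{cu}(o)\cap\cF^{cs}(o')$. Suppose that $o''\ne o$, and orient $E^u$ so that $o''$ is on the right of $o$. By (H1), the strong unstable distance from $x_m$ to $\beta^mo''$ is less than $1$. Hence, for every $m$, the point $x_m$ comes strictly before
$$y_m=\mu(\beta^mo,\beta^mo'')=B^m(y_0).$$
The open orbit segment $(x_{m+1},y_{m+1})$ is contained in $B((x_m,y_m))$. So the finite number of points of $\Sigma$ in $(x_m,y_m)$ does not increase, and it is eventually constant. Let $z_m$ be the first of these points, or $y_m$ if there is none. For large $m$ we have $z_{m+1}=B(z_m)$, and \eqref{e.cell} gives
$$|[x_{m+1},z_{m+1}]|\le|[x_m,z_m]|+C-(C+1).$$
This cannot hold for all large $m$. Thus $o''=o$, which proves (2). \qed

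\section{Linear or exponential growth: proof of Theorem~\ref{t.growth}}

In view of Proposition~\ref{p.fast}(1), Theorem~\ref{t.growth} follows from the next statement. It also shows that linear growth is equivalent to being virtually twist-like.

\begin{theorem}\label{t.alternative}
Either $\beta$ is virtually twist-like, or $\ell(\beta^n\gamma)$ grows exponentially for some reversible closed orbit $\gamma$. The first case occurs if $M$ is a graph manifold and $\beta$ is homotopic to the identity.
\end{theorem}

\subsection{An estimate in hyperbolic pieces}

Let $H$ be a torsion-free lattice of isometries of $\HH^3$. Remove an invariant family of open horoballs with disjoint closures, to obtain a space $\Omega$ on which $H$ acts cocompactly. Let $d_\Omega$ be its path metric. The next lemma is an instance of the exponential divergence of relatively hyperbolic spaces, and we use the bisection argument of \cite{Si}.

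\begin{lemma}\label{l.log}
Let $g\in H$ be loxodromic and let $p\in\Omega$ lie on its axis. There is $C$ such that every $g$-invariant path in $\Omega$, with a fundamental domain of length at most $L$, where $L\ge2$, comes within $d_\Omega$-distance $C\log L$ of $p$.
\end{lemma}

\begin{proof}
There is $D$ with the following property: if a geodesic segment with ends in $\Omega$ passes within distance $1$ of $q\in\Omega$, then it contains a point $q'\in\Omega$ with $d_\Omega(q,q')\le D$. Indeed, from depth at most $1$ in a horoball, a geodesic exits within length $2$ in one of its two directions. By cocompactness, points of $\Omega$ at bounded hyperbolic distance are at bounded $d_\Omega$-distance.

Fix $j$ such that, for every $x$, the geodesic $[x,g^jx]$ passes within distance $1$ of a point of $\langle g\rangle p$. After translating by a power of $g$, we get a subpath of length at most $jL$ whose geodesic chord contains a point of $\Omega$ within $D$ of $p$. Cut the subpath into halves. Since triangles are $1$-thin, the chord of one half contains a point of $\Omega$ within $D$ of the previous point. After $\lceil\log_2(jL)\rceil$ steps the subpath has length at most $1$, and the lemma follows.
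\end{proof}

\subsection{Proof of Theorem~\ref{t.alternative}}

We may pass to finite covers and to powers of $\beta$, so we assume that $\beta$ is oriented.

If $\Gamma$ is virtually solvable, we may assume by \cite{Pl} that $X$ is orbit equivalent to the suspension of a hyperbolic toral automorphism. Then $\operatorname{Out}(\Gamma)$ is finite, and each $g\ne1$ fixes at most one point of $\cO$. A power of $\beta$ has a lift commuting with $\Gamma$. It fixes all closed orbits, so it is twist-like.

Otherwise, after a finite cover, every JSJ component is hyperbolic or is an oriented circle bundle over an oriented surface of negative Euler characteristic, see \cite{AFW}. A power of $\beta$ preserves each JSJ torus and each component up to homotopy. We apply Mostow rigidity to the hyperbolic components and the Nielsen--Thurston classification \cite{FLP} to the bases of the others. Let $\cT$ consist of the JSJ tori and of the vertical tori over the reducing curves.

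After taking a further power, we have the following for each piece $P$, with stabilizer $H$. There is a lift of $\beta$ such that $\theta(g)=\beta g\beta^{-1}$ is an automorphism of $H$ which permutes the stabilizers of the walls of $P$, and one of three cases occurs:
\begin{itemize}
\item[(a)] $P/H$ is hyperbolic and $\theta$ is the identity;
\item[(b)] $P/H$ is a circle bundle over a surface $S$ with $\chi(S)<0$, the fiber $z\in H$ is central and fixed by $\theta$, and $\theta$ induces the identity on $\pi_1(S)$;
\item[(c)] as in (b), except that $\theta$ induces a pseudo-Anosov class on $S$.
\end{itemize}
We show that either a reversible orbit grows exponentially, or a single power of $\beta$ fixes all the closed orbits in the definition of twist-like. So let $g\in H\setminus\{1\}$ fix an orbit $o$, lying over the closed orbit $\gamma$.

\smallskip\noindent\emph{Trees with pivots.} By (L2), a power of $\beta$ fixes all closed orbits under pivots. By Remark~\ref{r.tree}, it fixes $\gamma$ if the tree of $g$ has a pivot. From now on, this tree is a string.

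\smallskip\noindent\emph{Peripheral elements.} Suppose that a non-trivial power of $g$ lies in the stabilizer $A\simeq\ZZ^2$ of a wall. Then $A$ preserves the string and acts on it by shifts. The kernel of this action fixes $o$, so it is cyclic. Thus some shift is not zero, and the string projects to finitely many closed orbits. By Lemma~\ref{l.string}, no element of $A$ has a different tree. The closed orbits obtained in this way therefore form a finite $\beta$-invariant set, and a power of $\beta$ fixes each of them.

In the remaining cases, no non-trivial power of $g$, or of $\theta^n(g)$, stabilizes a wall of $P$. By Lemma~\ref{l.walls}(3),
\begin{equation}\label{e.near}
\beta^n(o)\subset V_R(P)\quad\text{for all }n.
\end{equation}
Note that $\theta^n(g)$ translates $\beta^n(o)$ by a time $j\,\ell(\beta^n\gamma)$, where the integer $j$ does not depend on $n$.

\smallskip\noindent\emph{Case (a).} Here $\beta$ commutes with $g$, so it shifts the string. If the shift is zero, $\gamma$ is fixed. Otherwise $\gamma$ is reversible by (L1), and $d(o,\beta^no)\ge\varepsilon_0\lfloor n/2\rfloor$ by Lemma~\ref{l.string}. By \eqref{e.near} and cocompactness, $\beta^no$ is at uniformly bounded distance from a $g$-invariant path in $P$ with a fundamental domain of length $O(\ell(\beta^n\gamma))$. The piece $P$ is equivariantly bi-Lipschitz to a space $\Omega$ as above, and $g$ is loxodromic. Lemma~\ref{l.log} yields
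$$\varepsilon_0\lfloor n/2\rfloor\le d(o,\beta^no)\le C'\log\ell(\beta^n\gamma)+C''$$
with constants independent of $n$. So $\ell(\beta^n\gamma)$ grows exponentially.

\smallskip\noindent\emph{Cases (b) and (c).} First, $g\notin\langle z\rangle$. If $P$ has walls, this is because $z$ stabilizes them. If it has none, a central $g$ would force all of $\Gamma$ to act on the string by shifts, with cyclic kernel, and $\Gamma$ would be solvable. Thus $g$ has a non-trivial, non-peripheral image in $\pi_1(S)$.

The element $z$ shifts the string by some integer $\nu$. Since $\langle g,z\rangle\simeq\ZZ^2$ cannot fix $o$, we have $\nu\ne0$. In particular $\gamma$ is reversible. Being central in $H$, the element $z$ has bounded displacement on $V_R(P)$. Lemma~\ref{l.string} then gives $|\nu|\le\nu_0$, with $\nu_0$ independent of $g$ and $P$.

In case (b), $\theta(g)=gz^i$ for some $i$. This element fixes $\beta(o)$ and shifts the string by $i\nu$, so $i=0$ by Lemma~\ref{l.string}. Hence $\beta$ commutes with $g$ and shifts the string. Then $\beta^{\nu_0!}$ acts on the string as a power of $z$, and it fixes $\gamma$.

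In case (c), \eqref{e.near} and cocompactness show that $\theta^n(g)$ is conjugate in $H$ to an element of word length $O(\ell(\beta^n\gamma))$. Under a pseudo-Anosov class, the length of every non-trivial, non-peripheral conjugacy class of $\pi_1(S)$ grows exponentially \cite{FLP}. Hence so does $\ell(\beta^n\gamma)$.

\smallskip
This proves the alternative. If $M$ is a graph manifold and $\beta$ is homotopic to the identity, only case (b) occurs, so $\beta$ is virtually twist-like. \qed

\section{The obstruction to a center foliation: proof of Theorem~\ref{t.obstruction}}

Let $h$ be the leaf conjugacy. Growth depends only on the permutation of the orbits, so we may assume that $\beta=hfh^{-1}$. By Theorem~\ref{t.growth}, it is enough to exclude exponential growth. We work in $\tM$.

By (H1), two nearby points of a center leaf lie in the same local leaf. So the ends $x,y$ of an unstable segment of $f$ of a fixed small length $r$ lie on different center leaves. By compactness, there is $\delta>0$ such that, for all such segments,
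\begin{equation}\label{e.apart}
\text{$h(x)$ is at distance more than $\delta$ from the orbit of $h(y)$.}
\end{equation}
We decrease $\delta$ so that $\beta$ sends $\delta$-close points to $\varepsilon_0$-close points, and we choose an integer $N\geq1$ with $K\varepsilon_0e^{-\lambda N}\le\delta$. For a compact orbit segment $I$, let $\Theta(I)$ be $\beta(I)$ shortened by $N$ at each end. It is empty if $|\beta(I)|<2N$. By (H2), for any orbit $o$,
\begin{equation}\label{e.trim}
I\subset V_\delta(o)\quad\Longrightarrow\quad\Theta(I)\subset V_\delta(\beta o).
\end{equation}

\begin{claim}
For every $D$ there is $n(D)$ such that $\Theta^{n(D)}(I)=\emptyset$ whenever $|I|\le D$.
\end{claim}

\begin{proof}
The condition $\Theta^m(I)\ne\emptyset$ is closed in $I$. If the claim fails, compactness gives a segment $I$ satisfying it for all $m$, and then a point $x$ with $\beta^mh(x)\in\Theta^m(I)$ for all $m\geq0$.

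Choose $y_m$ so that $f^m(y_m)$ is at unstable distance $r$ from $f^m(x)$. Then $y_m\to x$. For large $m$, the segment $I$ lies in the $\delta$-neighborhood of the orbit of $h(y_m)$. Applying \eqref{e.trim} $m$ times, we find that $h(f^mx)$ is within $\delta$ of the orbit of $h(f^my_m)$. This contradicts \eqref{e.apart}.
\end{proof}

Let $L(m)$ be the least integer bounding $|\beta^m(J)|$ for all segments $J$ of length $1$. This sequence is submultiplicative, so $\rho=\lim L(m)^{1/m}$ exists and $L(m)\ge\rho^m$. We must show that $\rho=1$.

If $|I|\le D$ and $m\ge n(D)$, then $\beta^m(I)$ is covered by the images of the parts removed at the successive steps. Hence $|\beta^m(I)|\le2N\sum_{i<m}L(i)$. Taking $D=L(j)$, we get for every $j$
$$L(m+j)\le2N\sum_{i<m}L(i)\quad\text{for all large }m.$$
Suppose that $\rho>1$. The series $\Phi(s)=\sum_{m\ge0} L(m)s^m$ converges for $0<s<1/\rho$, and it tends to infinity as $s\to1/\rho$. The last inequality gives a polynomial $p_j$ such that
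$$\Phi(s)\le p_j(s)+\frac{2Ns^{j+1}}{1-s}\,\Phi(s).$$
For large $j$, the fraction is at most $1/2$ on $(0,1/\rho)$. Then $\Phi$ is bounded, a contradiction. \qed

\section{Center curves and orbits: proof of Theorem~\ref{t.criterion}}

In this section $X$ is $\varphi$-transverse to itself. We work with $f_t=X_t\circ\varphi\circ X_t$, which is smoothly conjugate to $\varphi\circ X_{2t}$. The cone argument of \cite[Section 2]{BGHP} shows that, as $t\to\infty$, the three bundles of $f_t$ converge uniformly to $E^s$, $\RR X$, $E^u$. It also shows that the norms of $Df_t$ on its stable bundle and of $Df_t^{-1}$ on its unstable bundle tend to $0$.

The correspondence between center curves and orbits is due to \cite{BFP}. We rederive it because we also need to know how far points move along the orbits.

\subsection{The self orbit equivalence associated to $\varphi$}\label{ss.beta}

By transversality, the lines $E^{cs}\cap D\varphi(E^{cu})$ and $E^{cu}\cap D\varphi^{-1}(E^{cs})$ are spanned, respectively, by continuous vector fields
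$$Z=X+v^s,\qquad Z'=X+v^u,\qquad\text{with } v^s\in E^s,\ v^u\in E^u.$$
They are tangent to $C^1$ foliations, so they define flows. The map $\varphi$ sends orbits of $Z'$ to orbits of $Z$.

\begin{lemma}\label{l.beta}
The uniform limits $p^s=\lim_{r\to+\infty}X_rZ_{-r}$ and $p^u=\lim_{r\to+\infty}X_{-r}Z'_r$ exist. They are homeomorphisms homotopic to the identity, and they conjugate the flows of $Z$ and $Z'$ to that of $X$. The map
$$\beta_\varphi=p^s\circ\varphi\circ(p^u)^{-1}$$
is a self orbit equivalence. It fixes every closed orbit $\gamma$ such that $\varphi(\gamma)=\gamma$.
\end{lemma}

\begin{proof}
The derivative of $r\mapsto X_rZ_{-r}(x)$ is $-DX_r(v^s)$, which lies in $E^s$ and is exponentially small. So $p^s$ exists, is homotopic to the identity, and moves points a bounded distance along strong stable leaves. Clearly $p^sZ_r=X_rp^s$. In particular $Z_r$ permutes the strong stable leaves. The symmetric statements hold for $p^u$.

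An orbit segment of $Z'$ and its image under $p^u$ are joined, inside a leaf of $\cF^{cu}$, by strong unstable segments of bounded length. So the derivatives of the holonomies of $\cF^{cu}$ along the two segments have bounded ratio, and they tend uniformly to infinity in negative time. Applying $\varphi$, we see that the derivative of the holonomy of $\varphi(\cF^{cu})$ along $Z$ tends uniformly to infinity in one time direction. Strong stable segments are transverse to $\varphi(\cF^{cu})$, so their images under the maps $Z_r$ have unbounded length.

If $p^s(x)=p^s(y)$, then $Z_r(x)$ and $Z_r(y)$ stay at bounded strong stable distance for all $r$. Hence $x=y$. Thus $p^s$ is injective, and it is a homeomorphism. The same holds for $p^u$.

The map $\beta_\varphi$ permutes the orbits of $X$. If it reversed their direction, it would send $\cF^{cu}$ to $\cF^{cs}$. As $p^u$ preserves $\cF^{cu}$ and $p^s$ preserves $\cF^{cs}$, we would get $\varphi(\cF^{cu})=\cF^{cs}$, contrary to transversality. Finally, if $\varphi(\gamma)=\gamma$, then $v^s$ and $v^u$ vanish on $\gamma$, so $p^s$ and $p^u$ are the identity on $\gamma$.
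\end{proof}

We write $\beta=\beta_\varphi$. We fix a lift of $\varphi$, and lift $p^s,p^u$ by the same formulas. This determines lifts of $\beta$, of $f_t$, and of the diffeomorphisms $f$ close to $f_t$.

\subsection{Shadowing of center curves}

A \emph{center curve} is a complete $C^1$ curve in $\tM$ tangent to $E^c_f$. By Peano's theorem there is one through each point, and every arc tangent to $E^c_f$ extends to one. We fix $\eta>0$, small in terms of $X$ only.

\begin{proposition}\label{p.shadow}
If $t$ is large and $f$ is $C^1$-close enough to $f_t$, then:
\begin{enumerate}
\item every center curve $c$ is at Hausdorff distance less than $\eta$ from a unique orbit $\Pi(c)$;
\item $\Pi(fc)=\beta\,\Pi(c)$;
\item if $x\in c$, and if $x^*\in\Pi(c)$ and $y^*\in\Pi(fc)$ are within $2\eta$ of $x$ and $f(x)$ respectively, then $y^*=X_s\beta(x^*)$ with $s\ge t-1$.
\end{enumerate}
\end{proposition}

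\begin{proof}
Write $f=X_t\varphi'X_t$, with $\varphi'$ close to $\varphi$ in the $C^1$ topology. Put $c^-=X_t(c)$ and $c^+=\varphi'(c^-)=X_{-t}(fc)$. Fix $\eta'>0$ much smaller than $\eta$.

The homeomorphism $a_r=X_rp^sX_{-r}$ conjugates the flow of $(X_r)_*Z$ to that of $X$. As $r\to\infty$, the maps $a_r$ tend uniformly to the identity and the fields $(X_r)_*Z$ tend uniformly to $X$. So these objects form a compact family indexed by $[0,\infty]$, and each field is uniquely integrable. By Ascoli's theorem, if the velocity of a curve is uniformly close to $(X_r)_*Z$, its image under $a_r$ is a pseudo-orbit of $X$ with small errors. By the shadowing lemma, this image is within Hausdorff distance $\eta'$ of an orbit. The closeness required does not depend on $r$.

We check that this applies to $X_r(c^+)$ for all $r\in[0,t]$. The curve $c^+$ is tangent to the planes $DX_{-t}(E^{cs}_f)$ and $D\varphi'DX_t(E^{cu}_f)$, which are close to $E^{cs}$ and $D\varphi(E^{cu})$. So it can be parametrized with velocity $X+w^s+w^u$, where $w^u\in E^u$, and $w^s\in E^s$ is close to $v^s$. The velocity of $X_r(c^+)$ differs from $(X_r)_*Z$ by
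$$DX_r(w^s-v^s)+DX_r(w^u).$$
The first term is small. The second has norm at most $\|DX_t(w^u)\|$, which is small because $fc$ is almost tangent to $X$.

Hence, for each $r\in[0,t]$, the curve $a_rX_r(c^+)=X_rp^s(c^+)$ is $\eta'$-close to an orbit $o^+$. These curves vary continuously in the Hausdorff distance, so $o^+$ does not depend on $r$. Symmetrically, all the curves $X_{-r}p^u(c^-)$, $r\in[0,t]$, are $\eta'$-close to one orbit $o^-$.

Taking $r=t$ shows that $c$ is close to $o^-$ and that $fc$ is close to $o^+$. This gives (1). For $r=0$, the curve $p^s(c^+)$ is close to $p^s\varphi(c^-)=\beta p^u(c^-)$, hence to $\beta(o^-)$. So $o^+=\beta(o^-)$, which is (2).

For (3), put $q=p^uX_t(x)$. The segment $X_{[-t,0]}(q)$ stays $\eta'$-close to $o^-$ and starts close to $x$. By (H1) and (H2), $q$ is close to a point $q^*\in o^-$ which comes after $x^*$. The point $q'=p^s\varphi'X_t(x)$ is then close to $\beta(q^*)$. The segment $X_{[0,t]}(q')$ stays $\eta'$-close to $o^+$ and ends at $a_tf(x)$, close to $f(x)$. By (H1) and (H2) again, $y^*$ is within time $1$ of $X_t\beta(q^*)$. As $\beta(q^*)$ comes after $\beta(x^*)$, this proves (3).
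\end{proof}

From now on, $f$ is as in Proposition~\ref{p.shadow}.

\begin{lemma}\label{l.injective}
\begin{enumerate}
\item Let $z\in\cW^u(x)$. If, for every large $m$, the points $f^m(x)$ and $f^m(z)$ are within $2\eta$ of a common leaf of $\cF^{cs}$, then $x=z$. The symmetric statement holds for $\cW^s$, $f^{-1}$ and $\cF^{cu}$.
\item The map $\Pi$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The leaves of $\cW^u$ are almost tangent to $E^u$. One which comes within $2\eta$ of a leaf of $\cF^{cs}$ crosses it nearby, and it crosses it only once. So the unstable segment from $f^m(x)$ to $f^m(z)$ has bounded length, which forces $x=z$.

Suppose that $\Pi(c)=\Pi(c')=o$, and let $x\in c$. Then $x$ is within $2\eta$ of $c'$. Since the bundles of $f$ are close to those of $X$, the local unstable leaf of $x$ meets the union of the local stable leaves through $c'$. This gives $y\in c'$ and $z\in\cW^u(x)\cap\cW^s(y)$. For large $m$, both $f^m(x)$ and $f^m(z)$ are within $2\eta$ of $\beta^mo$, so $x=z$ by (1). The symmetric statement gives $x=y$. Thus $c\subset c'$, and likewise $c'\subset c$.
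\end{proof}

\begin{lemma}\label{l.conjugacy}
If a foliation is tangent to $E^c_f$, then it is invariant and $f$ is leaf conjugate to $\beta$.
\end{lemma}

\begin{proof}
Let $c_x$ be the leaf through $x\in\tM$, and let $h(x)$ be the point of $\Pi(c_x)$ closest to $x$. Orbits have tubular neighborhoods of uniform size by (H1), and $c_x$ is almost tangent to $X$. So $h$ maps $c_x$ diffeomorphically onto $\Pi(c_x)$. By Lemma~\ref{l.injective}, $h$ is injective.

If $x_n\to x$, the leaves $c_{x_n}$ converge to $c_x$ on compact sets. So longer and longer orbit segments centered at $h(x)$ lie in $V_{3\eta}(\Pi(c_{x_n}))$, and (H2) gives $h(x_n)\to h(x)$. Being equivariant, $h$ descends to a continuous injection of $M$, that is, to a homeomorphism.

In particular, every orbit is the image of a leaf under $\Pi$. As $\Pi$ is injective, every center curve is a leaf, so the foliation is invariant. We conclude by Proposition~\ref{p.shadow}(2).
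\end{proof}

\subsection{End of the proof of Theorem~\ref{t.criterion}}

If $\beta$ has exponential growth, Lemma~\ref{l.conjugacy} and Theorem~\ref{t.obstruction} show that no foliation is tangent to $E^c_f$. This is the second case of the theorem.

Otherwise $\beta$ is virtually twist-like by Theorem~\ref{t.alternative}, and it has linear growth. Take $t\ge N+1$, where $N$ is given by Proposition~\ref{p.fast} for both $(X,\beta)$ and $(-X,\beta^{-1})$. Replacing $(X,\varphi,f)$ by $(-X,\varphi^{-1},f^{-1})$ exchanges $p^s$ with $p^u$ and replaces $\beta$ by $\beta^{-1}$. So each statement below has a version for $f^{-1}$.

\begin{claim}\label{c.key}
Let $c,c'$ be center curves. Suppose that there are points $x_m\in f^m(c)$ with $d(x_{m+1},f(x_m))\le\eta$ and $d(x_m,f^mc')\le\eta$ for all $m\ge0$. Then $\Pi(c)$ and $\Pi(c')$ lie in the same leaf of $\cF^{cs}$.
\end{claim}

\begin{proof}
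Choose $x_m^*\in\beta^m\Pi(c)$ within $\eta$ of $x_m$. By Proposition~\ref{p.shadow}, we have $x^*_{m+1}=X_{t_m}\beta(x_m^*)$ with $t_m\ge N$, and $d(x_m^*,\beta^m\Pi(c'))\le3\eta\le\varepsilon_0$. Apply Proposition~\ref{p.fast}(2).
\end{proof}

\noindent\emph{Unique integrability.} Let $c,c'$ pass through the same point $x$. Claim~\ref{c.key} with $x_m=f^m(x)$, and its version for $f^{-1}$, show that $\Pi(c)$ and $\Pi(c')$ have the same weak stable and weak unstable leaves. So $\Pi(c)=\Pi(c')$, and $c=c'$ by Lemma~\ref{l.injective}. The center curves therefore form a foliation $\cW^c$. By Lemma~\ref{l.conjugacy}, $f$ is leaf conjugate to $\beta$.

\smallskip\noindent\emph{Dynamical coherence.} The union of the local stable leaves through a center arc is a $C^1$ disc tangent to $E^{cs}_f$ \cite[Section 3]{BI}. Both $E^s_f$ and $E^c_f$ are uniquely integrable, so this disc contains a stable arc and a center arc around each of its interior points. Two such discs thus agree near any common interior point, and the discs are the plaques of an invariant foliation $\cW^{cs}$. We obtain $\cW^{cu}$ in the same way.

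\smallskip\noindent\emph{Plaque expansivity.} Let $(x_m)$, $(y_m)$ be as in the definition for $\cW^{cs}$, with $\varepsilon$ small depending on $f$. They lift to sequences in $\tM$ with the same properties. Let $z=\cW^u_{loc}(x_0)\cap\cW^{cs}_{loc}(y_0)$. We must show that $z=x_0$.

Put $x_0'=x_0$ and $y_0'=\cW^c_{loc}(z)\cap\cW^s_{loc}(y_0)$. Define inductively
$$x'_{m+1}=\cW^c_{loc}(f(x'_m))\cap\cW^s_{loc}(x_{m+1}),\qquad y'_{m+1}=\cW^c_{loc}(f(y'_m))\cap\cW^s_{loc}(y_{m+1}).$$
The stable distance $s_m$ from $x'_m$ to $x_m$ satisfies $s_{m+1}\le K'(\|Df|_{E^s_f}\|s_m+\varepsilon)$, where $K'$ depends only on $X$. For large $t$ we have $K'\|Df|_{E^s_f}\|\le1/2$. So the points $x'_m$ are all defined, and $s_m\le2K'\varepsilon$. In the same way $d(y'_m,y_m)=O(\varepsilon)$.

Claim~\ref{c.key} now applies to $c=\cW^c(x_0)$, $c'=\cW^c(z)$ and the points $x'_m$. It follows that $f^m(x_0)$ and $f^m(z)$ are within $\eta$ of a common leaf of $\cF^{cs}$ for all $m\geq 0$. Lemma~\ref{l.injective}(1) gives $z=x_0$. Thus $\cW^{cs}$ is plaque expansive. So is $\cW^{cu}$ by symmetry, and hence so is their intersection $\cW^c$. \qed

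\section{Dehn twists and other examples}

\subsection{Proof of Theorem~\ref{t.twists}}

The construction of the diffeomorphisms follows \cite{BZ,BGP,BGHP}. We recall it in order to see how they act on closed orbits.

Assume first that the tori are disjoint. Take disjoint flow collars $T_i\times[0,3\delta]$ in which $X=\partial_s$. Let $\Psi_i(x,s)=(\psi_s(x),s)$ be a Dehn twist directed by $u_i$, supported in $T_i\times[\delta,2\delta]$, with $\psi_s(\cF^u_{T_i})\pitchfork\cF^s_{T_i}$. It exists by \cite{BZ}, since $u_i\in G_{T_i}$. Let $Y=\rho X$, where $\rho>0$ equals $1$ outside the collars, depends only on $s$ inside them, and equals $1/n$ for $s\in[\delta,2\delta]$.

In a collar, $E^s$ is locally spanned by $e^s(x)+a(x)\partial_s$, with $e^s$ tangent to $\cF^s_{T_i}$. Consider the line field equal to $E^s$ outside the collars and spanned by $e^s+a\rho\,\partial_s$ inside. It is continuous, invariant under the flow of $Y$, and complementary to $Y$ in $E^{cs}$. So it is the strong stable bundle of $Y$. On $T_i\times[\delta,2\delta]$ it tends to $\RR e^s$ as $n\to\infty$. Likewise the strong unstable bundle tends to $\RR e^u$, with $e^u$ tangent to $\cF^u_{T_i}$.

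Now $D\Psi_i(e^u)$ is transverse to $E^{cs}=\RR e^s\oplus\RR\partial_s$, and $D\Psi_i^{-1}(e^s)$ is transverse to $E^{cu}$. Hence, for large $n$, the field $Y$ is $\varphi$-transverse to itself, where $\varphi=\Psi_1\cdots\Psi_k$.

If the tori intersect, we build a time change $Y^i$ and a twist $\Psi_i$ for each torus separately. We put
$$\varphi=(Y^1_r\Psi_1Y^1_r)\circ\cdots\circ(Y^k_r\Psi_kY^k_r).$$
All these flows have the same weak bundles. For large $r$, the $i$-th factor sends any given compact set of lines transverse to $E^{cs}$ close to the strong unstable bundle of $Y^i$. Its inverse has the symmetric property. So $X$ is $\varphi$-transverse to itself for large $r$.

Every closed orbit crosses a transverse torus positively. A reversible orbit also has non-positive intersection number with the torus, so it is disjoint from it, and hence from its flow collar. In both constructions, therefore, $\varphi(\gamma)=\gamma$ for every reversible orbit $\gamma$. By Lemma~\ref{l.beta}, $\beta_\varphi$ fixes every reversible orbit. It has linear growth by Theorem~\ref{t.growth}, and Theorem~\ref{t.criterion} concludes. \qed

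\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c.surface}]
The ``only if'' part is the main theorem of \cite{BFFP}. Conversely, \cite[Section 3]{BGHP} provides a volume preserving $\varphi$ in the induced class such that the geodesic flow is $\varphi$-transverse to itself. As $\beta_\varphi$ is homotopic to $\varphi$, it acts on closed geodesics as $\tau$ does.

If $\tau$ has no pseudo-Anosov component, a power of $\tau$ is a product of Dehn twists along disjoint curves. So no closed geodesic grows exponentially, and $\varphi\circ X_t$ is stably coherent for large $t$ by Theorem~\ref{t.criterion}. Stable coherence is an open property. Stable ergodicity is dense among volume preserving partially hyperbolic diffeomorphisms with one-dimensional center \cite{HHU}, so a small perturbation has both properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.realize}]
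One implication is Theorem~\ref{t.obstruction}. For the other, we use the following result of \cite[Section 1 and Appendix]{BM}. Under our orientability assumptions, for each self orbit equivalence $\beta$ and each $\varepsilon>0$ there is a smooth diffeomorphism $\varphi$, $\varepsilon$-close to $\beta$ in the $C^0$ topology, such that $X$ is $\varphi$-transverse to itself and $D\varphi$ sends each weak bundle $\varepsilon$-close to itself.

Take $\varepsilon$ small, and let $o$ be an orbit in $\tM$. The surface $\varphi(\cF^{cu}(o))$ is almost tangent to $E^{cu}$ and contains the curve $\varphi(o)$, which follows $\beta(o)$. It therefore cuts $\cF^{cs}(\beta o)$ along an orbit $e$ of $Z$ which stays close to $\varphi(o)$ and to $\beta(o)$ inside the respective leaves. Distinct orbits in a weak leaf do not stay at bounded distance in that leaf. So $p^s(e)=\beta(o)$ and $p^u(\varphi^{-1}e)=o$, that is, $\beta_\varphi(o)=\beta(o)$. Theorem~\ref{t.criterion} concludes.
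\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.graph}]
For such a flow, all the trees of (L1) are bi-infinite strings. There is a self orbit equivalence $\beta$, homotopic to the identity, with a lift which shifts each of them by $2$ \cite{Ba1,Fe1}. By Theorem~\ref{t.alternative}, $\beta$ is virtually twist-like, so it has linear growth and Corollary~\ref{c.realize} applies.

The flow is neither a suspension nor, up to finite covers, a geodesic flow. By \cite[Section 4]{BF}, some string projects to infinitely many closed orbits. These orbits are not periodic under $\beta$, so the corresponding center leaves are not periodic.
\end{proof}

\end{document}
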